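\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\ssubset}{\subset\subset}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[The Bergman projection on $\C$-convex domains]{Regularity of the Bergman projection on $\C$-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W05, 32F17, 32A25}
\keywords{Bergman projection, global regularity, $\C$-convexity}

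\begin{abstract}
Let $\Omega\ssubset\C^n$ be a smoothly bounded $\C$-convex domain. We prove that the Bergman projections and the $\dbar$-Neumann operators of $\Omega$ are continuous on all Sobolev spaces of non-negative order, at every form level. An example shows that $\Omega$ need not have a defining function which is plurisubharmonic on the boundary. The proof goes through a regularity criterion for arbitrary smoothly bounded pseudoconvex domains: it suffices that the integrals of the D'Angelo form along curves tangent to the null space of the Levi form be bounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\ssubset\C^n$, $n\geq2$, be a smoothly bounded domain. The $\dbar$-closed forms make up a closed subspace of $L^2_{0,j}(\Omega)$, and the orthogonal projection onto it is the Bergman projection $B_j$. When $\Omega$ is pseudoconvex, the complex Laplacian on $(0,j)$-forms, $j\geq 1$, has a bounded inverse, the $\dbar$-Neumann operator $N_j$. These operators are called globally regular if they preserve smoothness up to the boundary. Pseudoconvexity does not guarantee this \cite{Bar92,Chr96}, but convexity does \cite{Che91,BS91}.

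Between these two conditions lies $\C$-convexity, which requires every non-empty intersection of $\Omega$ with a complex line to be connected and simply connected. For smoothly bounded domains it is the same as lineal convexity: no complex tangent hyperplane meets $\Omega$. Whether global regularity holds in this class has, as far as we know, remained open. We show that it does.

\begin{theorem}\label{T:Main}
Let $\Omega\ssubset\C^n$ be a smoothly bounded $\C$-convex domain. Then $B_j$, $0\leq j\leq n$, and $N_j$, $1\leq j\leq n$, are continuous on the Sobolev space $H^s_{0,j}(\Omega)$ for every $s\geq0$. In particular, they are globally regular.
\end{theorem}

By \cite{BC82,DF82}, it follows that every proper holomorphic map from such a domain onto a smoothly bounded pseudoconvex domain in $\C^n$ extends smoothly to the closure.

Theorem \ref{T:Main} was known for domains of finite type \cite{Cat87}. More generally, it was known when $b\Omega$ contains no analytic disc, since Zimmer \cite{Zim21} showed that $N_1$ is then compact. For boundaries containing discs, the closest result is that of Boas and Straube \cite{BS91}. They prove regularity when $\Omega$ has a defining function which is plurisubharmonic on $b\Omega$, and this covers convex domains. The criteria of \cite{Str08,Har11,LS22} ask for suitable families of defining functions, which were not known to exist on $\C$-convex domains. Theorem \ref{T:Main} cannot be reduced to the convex case by a change of coordinates \cite{PZ12}. It cannot be obtained by verifying the hypothesis of \cite{BS91} either.

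\begin{theorem}\label{T:Example}
There is a bounded $\C$-convex domain in $\C^4$, with smooth real-algebraic boundary, and a boundary point near which no smooth local defining function is plurisubharmonic on the boundary.
\end{theorem}

Pseudoconvex domains with this defect were found by Forn\ae ss \cite{For79} and Behrens \cite{Beh85}.

Our starting point is the mechanism that Herbig and McNeal \cite{HM06} place at the center of their proof of regularity. The commutator of a transverse vector field with the $\dbar$-complex is governed by the mixed, normal--tangential, part of the complex Hessian of a defining function. If that Hessian is non-negative, the Cauchy--Schwarz inequality bounds the mixed part by the tangential part. The mixed part is the D'Angelo form $\alpha$ (see Section \ref{S:Prelim}), and so $\alpha$ vanishes on the null space of the Levi form; compare also \cite{BS91}.

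On a $\C$-convex domain, only the restriction of the real Hessian to the complex tangent space has a sign, and this restriction does not contain $\alpha$. We therefore look for a non-negative Hessian elsewhere. We pass to the cone over $b\Omega$ in $\C^{n+1}$, whose second fundamental form turns out to have exactly one negative eigenvalue. A Legendre transform in one variable removes that eigenvalue, and the Cauchy--Schwarz inequality becomes available again. It no longer shows that $\alpha$ vanishes. It shows that the integrals of $\alpha$ along \emph{null curves} are bounded. By a null curve we mean a Lipschitz curve in the set of points of infinite type which is tangent to the null space of the Levi form. This is enough, on any pseudoconvex domain.

\begin{theorem}\label{T:Curves}
Let $\Omega\ssubset\C^n$ be a smoothly bounded pseudoconvex domain. Suppose that $\sup_\sigma\left|\int_\sigma\alpha\right|<\infty$, where $\sigma$ ranges over all null curves. Then the conclusion of Theorem \ref{T:Main} holds.
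\end{theorem}

We prove this by constructing the vector fields required by a theorem of Boas and Straube \cite{BS93}, from which the Sobolev estimates are then quoted. The condition on curves is in fact equivalent to the existence of such fields with real normal component.

Theorem \ref{T:Curves} assumes nothing about the structure of the set of points of infinite type. It contains the theorem of \cite{BS91}, where all the integrals vanish. It contains the case, treated in \cite{BS93}, where this set lies in a submanifold on which $\alpha$ is exact. It also gives regularity whenever the set contains no non-constant rectifiable curve, however large its measure or dimension may be.

Section \ref{S:Prelim} fixes notation and states the results we quote. Section \ref{S:BasEst} establishes the bound on the integrals of $\alpha$, Proposition \ref{P:Bound}, and is the only place in the proof of Theorem \ref{T:Main} where more than pseudoconvexity is used. Theorems \ref{T:Main} and \ref{T:Curves} are proved in Section \ref{S:Proof}, and Theorem \ref{T:Example} in Section \ref{S:Example}.

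\section{Preliminaries}\label{S:Prelim}

Let $r$ be a smooth defining function of $\Omega$. We identify real tangent vectors, and also vectors of type $(1,0)$, with elements of $\C^n$, and we write $\langle\xi,\eta\rangle=\sum\xi_k\bar\eta_k$. Set
\[
\partial r(\xi)=\sum_k r_{z_k}\xi_k,\qquad
\dbar_\eta=\sum_k\bar\eta_k\frac{\partial}{\partial\bar z_k},\qquad
\cL_r(\xi,\eta)=\sum_{k,l}r_{z_k\bar z_l}\xi_k\bar\eta_l .
\]
The real Hessian $\cH_r$, a symmetric $\R$-bilinear form, is related to the complex Hessian $\cL_r$ by
\begin{equation}\label{E:Hessians}
\cH_r(\xi,\eta)+\cH_r(i\xi,i\eta)=4\re\cL_r(\xi,\eta).
\end{equation}
For $p\in b\Omega$, let $T^c_p=\ker\partial r$ be the complex tangent space. The Levi form is the restriction of $\cL_r$ to $T^c_p$, and we write it as $\langle\Lambda_p\xi,\eta\rangle$ with a self-adjoint operator $\Lambda_p$ on $T^c_p$. Its null space is $\cN_p=\ker\Lambda_p$.

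\begin{definition}
The boundary $b\Omega$ satisfies condition $(C)$ at $p$ if $\cH_r(\xi,\xi)\geq0$ for all $\xi\in T^c_p$.
\end{definition}

This condition does not depend on $r$, and it implies $\Lambda_p\geq0$ by \eqref{E:Hessians}. A smoothly bounded domain in $\C^n$, $n\geq2$, is $\C$-convex if and only if $(C)$ holds at every boundary point; see \cite[Section 2.5]{APS04} and \cite{Kis98}.

From now on $\Omega$ is pseudoconvex, and $K\subset b\Omega$ is the set of points of infinite type. It is compact \cite{DAn82}. Near $b\Omega$ define the $(1,0)$ vector field
\[
X_0=\Bigl(\sum_k|r_{z_k}|^2\Bigr)^{-1}\sum_k r_{\bar z_k}\frac{\partial}{\partial z_k},
\]
so that $X_0r=1$. We define the real $1$-form
\begin{equation}\label{E:alpha}
\alpha(\xi)=2\re\cL_r(X_0,\xi).
\end{equation}
On $T^c_p$ this is the D'Angelo form; see \cite[Chapter 5]{Str10}. For $\xi\in\cN_p$, the value $\alpha(\xi)$ is unchanged if a vector in $T^c_p$ is added to $X_0$. It follows that replacing $r$ by $e^hr$ replaces $\alpha$ by $\alpha+dh$ on $\cN_p$.

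\begin{definition}
A null curve is a Lipschitz map $\sigma$ from a compact interval to $K$ such that $\dot\sigma(t)\in\cN_{\sigma(t)}$ for almost every $t$.
\end{definition}

A change of defining function alters $\int_\sigma\alpha$ by at most $2\max_{b\Omega}|h|$. The hypothesis of Theorem \ref{T:Curves} is therefore independent of $r$.

If $X$ is a $(1,0)$ vector field and $\eta\in\C^n$ is constant, the product rule gives
\begin{equation}\label{E:Comm}
\partial r\bigl([X,\dbar_\eta]\bigr)=\cL_r(X,\eta)-\dbar_\eta(Xr).
\end{equation}
The analytic result we quote is the following; see also \cite{BS99} and \cite[Chapter 5]{Str10}.

\begin{theorem}[Boas--Straube \cite{BS93}]\label{T:BS}
Let $\Omega\ssubset\C^n$ be smoothly bounded and pseudoconvex. Suppose there is a constant $C$ such that, for every $\epsilon>0$, some smooth $(1,0)$ vector field $X$ on a neighborhood of $K$ satisfies there
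\[
C^{-1}<|Xr|<C,\qquad|\arg Xr|<\epsilon,\qquad
\bigl|\partial r\bigl([X,\partial/\partial\bar z_k]\bigr)\bigr|<\epsilon,\quad 1\leq k\leq n .
\]
Then $B_j$, $0\leq j\leq n$, and $N_j$, $1\leq j\leq n$, are continuous on $H^s_{0,j}(\Omega)$ for all $s\geq0$.
\end{theorem}

We shall repeatedly use the Cauchy--Schwarz inequality in this form: if $G$ is a non-negative symmetric bilinear form and $G(\xi,\xi)=0$, then $G(\xi,\cdot)=0$. The notation $a\lesssim b$ means $a\leq Cb$, with $C$ independent of the variables under consideration.

\section{Basic Estimates}\label{S:BasEst}

The goal of this section is Proposition \ref{P:Bound}. We begin with a fact about real functions. It is a relative of the classical results on level sets of the gradient map, see \cite{HN59}, but we assume that the index of the Hessian is constant and make no assumption on its rank.

\begin{lemma}\label{L:Kernel}
Let $u$ be a smooth, real-valued function near $0\in\R^m$ with $\nabla u(0)=0$. Suppose that $\Hess u$ has exactly one negative eigenvalue at every point. Then the kernel of $\Hess u$ is the same subspace of $\R^m$ at all critical points of $u$ near $0$.
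\end{lemma}

\begin{proof}
Choose linear coordinates $(s,y)\in\R\times\R^{m-1}$ with $u_{ss}(0)<0$. For $\tau$ near $0$ and $y$ in a small ball $B$ about $0$, the equation $u_s(s,y)=\tau$ has a unique small solution $s=s(\tau,y)$, and this solution is smooth. Put
\[
g(\tau,y)=u(s(\tau,y),y)-\tau s(\tau,y),\qquad G(\tau,y)=\Hess_yg(\tau,y).
\]
Then $g_\tau=-s$ and $\nabla_yg=\nabla_yu$. Since $d_ys=-u_{sy}/u_{ss}$, completing the square shows that the quadratic form $\Hess u$ at the point $(s(\tau,y),y)$ is
\[
(\dot s,\eta)\longmapsto u_{ss}\bigl(\dot s-d_ys(\eta)\bigr)^2+G(\eta,\eta).
\]
The first term accounts for the one negative eigenvalue. Hence $G\geq0$ for all $(\tau,y)$, and
\begin{equation}\label{E:Kernel}
\ker\Hess u=\bigl\{(d_ys(\eta),\eta)\;:\;\eta\in\ker G\bigr\}.
\end{equation}

The critical points of $u$ near $0$ are the points $(s(0,y),y)$ with $y\in F$, where $F$ is the set on which the convex function $g(0,\cdot)$ attains its minimum over $B$. We may assume this minimum is $0$. Let $y_0,y_1\in F$. Then $y_t=(1-t)y_0+ty_1$ lies in $F$ for $0\leq t\leq1$.

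Suppose $\eta\in\ker G(0,y_0)$. By convexity, as $\epsilon\to0$,
\[
0\leq g\bigl(0,y_t+(1-t)\epsilon\eta\bigr)\leq(1-t)\,g(0,y_0+\epsilon\eta)=o(\epsilon^2).
\]
Thus $G(0,y_t)(\eta,\eta)=0$ for $t<1$, and for $t=1$ by continuity. The Cauchy--Schwarz inequality gives $\eta\in\ker G(0,y_1)$. By symmetry, $E=\ker G(0,y)$ does not depend on $y\in F$. Moreover $y_1-y_0\in E$, because $g(0,\cdot)$ is constant on the segment from $y_0$ to $y_1$.

Next let $y\in F$ and $\eta\in E$. The function $\tau\mapsto G(\tau,y)(\eta,\eta)$ is non-negative and vanishes at $\tau=0$, so its derivative vanishes there. As $g_\tau=-s$, this says $\Hess_ys(0,y)(\eta,\eta)=0$. By polarization, $\Hess_ys(0,y)$ vanishes on $E\times E$. Consequently, for $\eta\in E$,
\[
\frac{d}{dt}\,d_ys(0,y_t)(\eta)=\Hess_ys(0,y_t)(y_1-y_0,\eta)=0 .
\]
So the right-hand side of \eqref{E:Kernel} is the same at $y_0$ and at $y_1$.
\end{proof}

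We shall apply the lemma to the cone over $b\Omega$. For $Z=(Z_0,Z')\in\C\times\C^n$ with $Z_0\neq0$, set
\[
R(Z)=|Z_0|^2\,r(Z'/Z_0),\qquad M=\{c\,(1,p)\;:\;c\in\C\setminus\{0\},\ p\in b\Omega\}.
\]
Then $M$ is a real hypersurface with defining function $R$. We say that $c\,(1,p)$ lies over $p$. Write $V\cdot V'=\re\langle V,V'\rangle$ for the real inner product on $\C^{n+1}$ and $\nabla$ for the real gradient. Since $R(cZ)=|c|^2R(Z)$, we have $\nabla R(cZ)=c\,\nabla R(Z)$.

For the rest of this section we normalize $r$, by multiplying it with a positive function, so that $|\nabla R(1,p)|=1$ for $p\in b\Omega$. The unit normal $\nu$ of $M$ then satisfies
\begin{equation}\label{E:Normal}
\nabla R=|Z_0|\,\nu\quad\text{on }M,\qquad\nu(cZ)=\frac{c}{|c|}\,\nu(Z).
\end{equation}
Let $S_Z=d\nu_Z$ be the shape operator, a symmetric operator on $T_ZM$, and let $\cK_Z=\ker S_Z$. For tangent vectors, $S_ZV\cdot V'=\cH_R(V,V')/|Z_0|$. The second formula in \eqref{E:Normal} gives
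\begin{equation}\label{E:Homog}
S_Z(cZ)=(\im c)\,i\nu(Z)\quad(c\in\C),\qquad
S_{cZ}(cV)=\frac{c}{|c|}\,S_ZV\quad(c\neq0).
\end{equation}
In particular $\cK_{cZ}=c\,\cK_Z$. Since $b\Omega$ is compact, there is also a constant $C_0$ such that
\begin{equation}\label{E:Sbound}
\|S_Z\|\leq C_0/|Z|\quad\text{on }M.
\end{equation}

\begin{lemma}\label{L:Cone}
Suppose $(C)$ holds at $p$, and let $Z=(1,p)$.
\begin{itemize}
\item[(i)] $S_Z$ has exactly one negative eigenvalue.
\item[(ii)] For $\xi\in\cN_p$, put $V_0=(0,\xi)$ and
\[
c(p,\xi)=-S_Z(iV_0)\cdot i\nu-i\,\bigl(S_ZV_0\cdot i\nu\bigr),\qquad V=V_0+c(p,\xi)Z .
\]
Then $V$ and $iV$ both belong to $\cK_Z$, and $\re c(p,\xi)=-\alpha(\xi)$.
\end{itemize}
\end{lemma}

\begin{proof}
The complex tangent space of $M$ at $Z$ is $H=\C Z\oplus(\{0\}\times T^c_p)$, and $T_ZM$ is the orthogonal sum of $H$ and $\R\,i\nu$. Let $Q(V,V')=S_ZV\cdot V'$. By \eqref{E:Homog}, $\C Z$ is $Q$-orthogonal to all of $H$. On $\{0\}\times T^c_p$ the form $Q$ equals $\cH_r$. Condition $(C)$ thus gives $Q\geq0$ on $H$, which is a real hyperplane in $T_ZM$. Hence $Q$ has at most one negative eigenvalue. Since $Q(iZ,iZ)=0$ and $Q(iZ,i\nu)=1$, it is indefinite. This proves (i).

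Let $\xi\in\cN_p$. By \eqref{E:Hessians}, the non-negative numbers $Q(V_0,V_0)$ and $Q(iV_0,iV_0)$ add up to zero, so both vanish. The Cauchy--Schwarz inequality on $H$ shows that $S_ZV_0$ and $S_Z(iV_0)$ are orthogonal to $H$. They are therefore real multiples of $i\nu$. With $c=c(p,\xi)$, this means
\[
S_ZV_0=-(\im c)\,i\nu,\qquad S_Z(iV_0)=-(\re c)\,i\nu .
\]
Now \eqref{E:Homog} gives $S_ZV=S_Z(iV)=0$.

It remains to identify $\re c$. Differentiate $\nabla R=|Z_0|\nu$ along the tangent vectors $V$ and $iV$, whose zeroth components are $c$ and $ic$. The derivatives of $\nu$ vanish, so that
\[
\cH_R(V,\cdot)=(\re c)\,dR,\qquad\cH_R(iV,\cdot)=-(\im c)\,dR
\]
on all of $\C^{n+1}$. Let $W=(0,X_0(p))$. Then $\partial R(W)=1$, hence $dR(W)=2$ and $dR(iW)=0$. By \eqref{E:Hessians},
\[
4\re\cL_R(W,V)=2\re c .
\]
On the other hand, differentiating Euler's identity $\sum\bar Z_kR_{\bar Z_k}=R$ gives $\cL_R(W,Z)=\partial R(W)=1$. Thus $\cL_R(W,V)=\cL_r(X_0,\xi)+\bar c$, and
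\[
4\re\cL_R(W,V)=2\alpha(\xi)+4\re c .
\]
Comparing the last two displays gives $\re c=-\alpha(\xi)$.
\end{proof}

The two lemmas combine to give the estimate we need.

\begin{proposition}\label{P:Bound}
Suppose $(C)$ holds on a neighborhood of $K$ in $b\Omega$. Then there is a constant $A$ such that
\[
\Bigl|\int_\sigma\alpha\Bigr|\leq A\qquad\text{for every null curve }\sigma .
\]
\end{proposition}

\begin{proof}
Let $\sigma:[0,1]\to K$ be a null curve. The function $c(t)=c(\sigma(t),\dot\sigma(t))$ is bounded and measurable. Define a Lipschitz curve in $M$ by
\[
Z_0(t)=\exp\int_0^tc(t')\,dt',\qquad Z(t)=Z_0(t)\,(1,\sigma(t)).
\]
By Lemma \ref{L:Cone}(ii),
\begin{equation}\label{E:Holonomy}
\int_\sigma\alpha=-\log|Z_0(1)| .
\end{equation}
We have $\dot Z=Z_0\bigl((0,\dot\sigma)+c\,(1,\sigma)\bigr)$. So the same lemma and \eqref{E:Homog} give
\begin{equation}\label{E:Lift}
\dot Z(t)\in\cK_{Z(t)}\quad\text{and}\quad i\dot Z(t)\in\cK_{Z(t)}\qquad\text{for almost every }t .
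\end{equation}
The first inclusion shows that $\nu(Z(t))$ is a constant vector $\nu_0$.

We claim that $\cK_{Z(t)}$ is constant as well. Fix $t_0$, and write $M$ near $Z(t_0)$ as the graph
\[
\{Z(t_0)+V-u(V)\,\nu_0\;:\;V\in T_{Z(t_0)}M\text{ small}\}.
\]
In this parametrization, the second fundamental form of $M$ is a positive multiple of $\Hess u$. All points of $M$ near $Z(t_0)$ lie over points where $(C)$ holds. By Lemma \ref{L:Cone}(i) and \eqref{E:Homog}, $\Hess u$ therefore has exactly one negative eigenvalue everywhere. The points of the graph with normal $\nu_0$ correspond to critical points of $u$. At these points the tangent space is $T_{Z(t_0)}M$, and $\cK_Z=\ker\Hess u$. Lemma \ref{L:Kernel} now shows that $\cK_{Z(t)}=\cK_{Z(t_0)}$ for $t$ near $t_0$. This proves the claim; denote the common subspace by $\cK$.

By the second inclusion in \eqref{E:Lift}, the number $d=\dist(iZ(t),\cK)$ does not depend on $t$. Clearly $d\leq|Z(t)|$. In the other direction, \eqref{E:Homog} and \eqref{E:Sbound} give
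\[
1=\bigl|S_{Z(t)}(iZ(t))\bigr|\leq\|S_{Z(t)}\|\,d\leq C_0\,d/|Z(t)| .
\]
Hence $d\leq|Z(t)|\leq C_0d$ for all $t$. Since $|Z|^2=|Z_0|^2(1+|\sigma|^2)$ and $Z_0(0)=1$, formula \eqref{E:Holonomy} yields the assertion with
\[
A=\log C_0+\tfrac12\log\Bigl(1+\max_{b\Omega}|z|^2\Bigr).\qedhere
\]
\end{proof}

\section{The Proof}\label{S:Proof}

Theorems \ref{T:Main} and \ref{T:Curves} are contained in the following more precise statement.

\begin{theorem}\label{T:Precise}
Let $\Omega\ssubset\C^n$ be a smoothly bounded pseudoconvex domain. The following conditions are equivalent.
\begin{itemize}
\item[(a)] There is a constant $A$ such that $\left|\int_\sigma\alpha\right|\leq A$ for every null curve $\sigma$.
\item[(b)] There is a constant $A'$ such that, for every $\epsilon>0$, some real $h\in C^\infty(b\Omega)$ satisfies $|h|\leq A'$ and
\[
|\alpha(\xi)-dh(\xi)|\leq\epsilon|\xi|\qquad\text{for }p\in K,\ \xi\in\cN_p .
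\]
\item[(c)] There is a constant $C$ such that, for every $\epsilon>0$, some smooth $(1,0)$ vector field $X$ near $b\Omega$ has these properties: on $b\Omega$, the function $Xr$ is real and $C^{-1}<Xr<C$; on $K$,
\[
\bigl|\partial r\bigl([X,\dbar_\eta]\bigr)\bigr|\leq\epsilon|\eta|\qquad\text{for all }\eta\in\C^n .
\]
\end{itemize}
They imply that $B_j$, $0\leq j\leq n$, and $N_j$, $1\leq j\leq n$, are continuous on $H^s_{0,j}(\Omega)$ for all $s\geq0$. They are satisfied if $(C)$ holds on a neighborhood of $K$ in $b\Omega$.
\end{theorem}

The equivalence of (b) and (c) is essentially due to Straube and Sucheston \cite{SS02}, and the correction of the vector field in Step I goes back to \cite{BS91}. We include the short arguments. The new implication is from (a) to (b). Its proof borrows the action potential from weak KAM theory; compare \cite{CIPP98}.

\begin{proof}
If $K$ is empty, the three conditions hold trivially and we may go directly to Step IV. So assume $K\neq\emptyset$.

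\medskip
\noindent{\bf I. Reduction to approximate primitives.}
\medskip

We show that (b) implies (c). Take $h$ as in (b), and extend it smoothly off $b\Omega$. Define a smooth section $\beta$ of the complex tangent bundle of $b\Omega$ by
\[
\langle\beta,\eta\rangle=\cL_r(X_0,\eta)-\dbar_\eta h,\qquad\eta\in T^c_p .
\]
Then $2\re\langle\beta,\eta\rangle=\alpha(\eta)-dh(\eta)$. At a point $p\in K$, the orthogonal projection of $\beta$ onto $\cN_p$ therefore has length at most $\epsilon/2$.

For $\delta>0$ set
\[
Y=-(\Lambda+\delta)^{-1}\beta,\qquad\beta_\delta=\beta+\Lambda Y=\delta(\Lambda+\delta)^{-1}\beta .
\]
These sections are smooth because $\Lambda\geq0$. Diagonalizing $\Lambda_p$, we see that $|\beta_\delta(p)|$ decreases, as $\delta$ decreases to $0$, to the length of the projection of $\beta(p)$ onto $\cN_p$. The open sets $\{|\beta_\delta|<\epsilon\}$ thus increase and cover $K$. Fix $\delta$ such that $|\beta_\delta|<\epsilon$ on $K$.

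Extend $Y$ smoothly to a neighborhood of $b\Omega$. After subtracting $(Yr)X_0$, we may assume $Yr=0$ there. Let $X'=e^h(X_0+Y)$, so that $X'r=e^h$. Write $\gamma(\eta)=\partial r([X',\dbar_\eta])$, which at each point is a conjugate-linear function of $\eta\in\C^n$. By \eqref{E:Comm},
\[
\gamma(\eta)=e^h\langle\beta_\delta,\eta\rangle\qquad\text{for }p\in b\Omega,\ \eta\in T^c_p .
\]
To handle the normal direction, set $X=X'+r\,\gamma(X_0)\,X_0$. On $b\Omega$ we still have $Xr=e^h$, and
\[
\partial r\bigl([X,\dbar_\eta]\bigr)=\gamma(\eta)-\overline{\partial r(\eta)}\,\gamma(X_0)=\gamma\bigl(\eta-\partial r(\eta)X_0\bigr).
\]
The vector $\eta-\partial r(\eta)X_0$ is the orthogonal projection of $\eta$ onto $T^c_p$. On $K$ the last expression is therefore at most $e^{A'}\epsilon|\eta|$ in modulus. As $A'$ is independent of $\epsilon$, (c) follows.

\medskip
\noindent{\bf II. Construction of the primitives (main step).}
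\medskip

We show that (a) implies (b), with $A'=A+1$. For $p\in b\Omega$ and $\xi\in\C^n$, put
\[
E_p\xi=\Bigl(\dist(p,K)\,\xi,\ \ \partial r(\xi),\ \ \Lambda_p\bigl(\xi-\partial r(\xi)X_0\bigr)\Bigr).
\]
This is linear in $\xi$ and continuous in $p$. The kernel of $E_p$ is $\cN_p$ if $p\in K$, and is $\{0\}$ otherwise. In this step, ``curve'' means a Lipschitz curve in $b\Omega$. Fix $\epsilon>0$, and let $T=(A+1)/\epsilon$.

\smallskip
\noindent\underline{Claim}: There is a $k>0$ such that every curve $\sigma$ of length at most $T$ satisfies
\begin{equation}\label{E:Short}
\int_\sigma\alpha-k\int|E_\sigma\dot\sigma|\,dt\leq A+1 .
\end{equation}

Suppose not. Then for each positive integer $k$ there is a curve $\sigma_k:[0,T]\to b\Omega$, with $|\dot\sigma_k|\leq1$, which violates \eqref{E:Short}. The integrals $\int_{\sigma_k}\alpha$ are bounded, so $E_{\sigma_k}\dot\sigma_k\to0$ in $L^1$. Passing to a subsequence, we may assume that $\sigma_k$ converges uniformly to a curve $\sigma$, and that $\dot\sigma_k\to\dot\sigma$ weakly in $L^2$. Both $E$ and $\alpha$ are linear in the tangent vector and have continuous coefficients. Hence
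\[
E_\sigma\dot\sigma=0\ \text{ almost everywhere},\qquad\int_\sigma\alpha\geq A+1 .
\]
In particular, $\sigma$ is not constant. It is, however, constant on each component of the relatively open set $\{t:\sigma(t)\notin K\}$. By continuity such a component is also closed in $[0,T]$, so this set must be empty. Thus $\sigma$ is a null curve, which contradicts (a). The Claim is proved.

Let $F(p,\xi)=\epsilon|\xi|+k|E_p\xi|$, and define
\[
I(\sigma)=\int_\sigma\alpha-\int F(\sigma,\dot\sigma)\,dt .
\]
By \eqref{E:Short}, $I(\sigma)\leq A+1-\epsilon T=0$ if $\sigma$ has length exactly $T$, and $I(\sigma)\leq A+1$ if it is shorter. Any curve can be cut into pieces of length $T$ and one shorter piece. So $I(\sigma)\leq A+1$ for all curves. Set
\[
\varphi(p)=\sup\{I(\sigma)\;:\;\sigma\text{ is a curve ending at }p\}.
\]
Constant curves are allowed, so $0\leq\varphi\leq A+1$.

Let $\tau$ be a curve from $p$ to $p'$. Concatenation gives $\varphi(p')\geq\varphi(p)+I(\tau)$. Applying this also to the reverse of $\tau$, we obtain
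\[
\Bigl|\varphi(p')-\varphi(p)-\int_\tau\alpha\Bigr|\leq\int F(\tau,\dot\tau)\,dt .
\]
Thus $\varphi$ is Lipschitz. At each point $p$ where it is differentiable,
\begin{equation}\label{E:Subsolution}
|d\varphi(\xi)-\alpha(\xi)|\leq F(p,\xi)\qquad\text{for all }\xi\in T_p\,b\Omega .
\end{equation}

It remains to smooth $\varphi$. Let $\{\chi_l\}$ be a finite partition of unity on $b\Omega$ subordinate to coordinate charts. Let $\varphi_l$ be a mollification of $\varphi$ in the $l$-th chart, by a non-negative kernel of radius $\varrho$. Then $d\varphi_l$ is an average of nearby values of $d\varphi$. As $\alpha$ and $F$ are continuous, \eqref{E:Subsolution} implies
\[
|d\varphi_l(\xi)-\alpha(\xi)|\leq F(p,\xi)+o(1)|\xi|
\]
uniformly on the support of $\chi_l$, as $\varrho\to0$. The function $h=\sum\chi_l\varphi_l$ is smooth and satisfies $0\leq h\leq A+1$. Moreover
\[
dh=\sum\chi_l\,d\varphi_l+\sum(\varphi_l-\varphi)\,d\chi_l ,
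\]
and the last sum tends to $0$ uniformly. For small $\varrho$ we therefore have $|dh(\xi)-\alpha(\xi)|\leq F(p,\xi)+\epsilon|\xi|$. If $p\in K$ and $\xi\in\cN_p$, the right-hand side equals $2\epsilon|\xi|$. This proves (b).

\medskip
\noindent{\bf III. The converse.}
\medskip

Assume (c), and write $Xr=e^h$ on $b\Omega$, so that $|h|\leq\log C$. The field $X-e^hX_0$ is complex tangential on $b\Omega$. For $p\in K$ and $\xi\in\cN_p$, formula \eqref{E:Comm} therefore gives
\[
2\re\partial r\bigl([X,\dbar_\xi]\bigr)=e^h\bigl(\alpha(\xi)-dh(\xi)\bigr).
\]
Hence a null curve of length $\ell$ satisfies $\left|\int_\sigma\alpha\right|\leq2\log C+2C\epsilon\ell$. Letting $\epsilon\to0$ gives (a).

\medskip
\noindent{\bf IV. The Sobolev estimates.}
\medskip

Assume (c). By continuity, the field $X$ satisfies the hypotheses of Theorem \ref{T:BS}, with $2\epsilon$ in place of $\epsilon$, on some neighborhood of $K$. That theorem gives the continuity of $B_j$ and $N_j$ on $H^s_{0,j}(\Omega)$. Finally, if $(C)$ holds near $K$, then (a) holds by Proposition \ref{P:Bound}.
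\end{proof}

Theorem \ref{T:Curves} is the statement that (a) implies the Sobolev estimates. A smoothly bounded $\C$-convex domain is pseudoconvex and satisfies $(C)$ everywhere, so Theorem \ref{T:Main} follows as well. Global regularity is then a consequence of the Sobolev embedding theorem.

\section{An Example}\label{S:Example}

In this section we prove Theorem \ref{T:Example}. The construction exploits the fact that $ab$ is dominated by $a^2+b^2$ but does not belong to the ideal of smooth functions generated by $a^2$ and $b^2$.

Denote points of $\C^4$ by $\zeta=(z,w)$, where $z=(x_1,x_2,a+ib)$ and $w=u+iv$, with $x_1,x_2\in\C$ and $a,b,u,v\in\R$. Set
\begin{align*}
\theta&=ab\,\re(x_1\bar x_2),\\
P&=a^2+b^2+v^2+(a^4+v^2)|x_1|^2+(b^4+v^2)|x_2|^2+v\theta,\\
r&=u+P+\lambda|\zeta|^{14},
\end{align*}
where $\lambda>2$ is a constant.

\begin{lemma}\label{L:ExConvex}
For $\lambda$ sufficiently large, the set $\{r\leq0\}$ is compact, $\nabla r\neq0$ on $\{r=0\}$, and $(C)$ holds at every point of $\{r=0\}$.
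\end{lemma}

\begin{proof}
All implied constants in this proof are independent of $\lambda$. If $r(\zeta)\leq0$, then $\lambda|\zeta|^{14}\leq|\zeta|+|\zeta|^5$. It follows that $|\zeta|<1$ and $\lambda|\zeta|^{13}\leq2$. So $|\zeta|$ is as small as we please once $\lambda$ is large.

Fix $\zeta$ with $r(\zeta)=0$. Let $\dot\zeta$ be a vector, with components $\dot x_1,\dot x_2,\dot a,\dot b,\dot u,\dot v$, such that $\partial r(\dot\zeta)=0$. The real Hessian of $\lambda|\zeta|^{14}$ on $\dot\zeta$ is at least $14\lambda|\zeta|^{12}|\dot\zeta|^2$.

Suppose first that $\lambda|\zeta|^{13}\geq1/28$. Then this lower bound is at least $|\dot\zeta|^2/(2|\zeta|)$, which dominates the bounded Hessian of $P$. Also,
\[
dr(\zeta)-r=13\lambda|\zeta|^{14}+O(|\zeta|^2)\geq\tfrac{13}{28}|\zeta|+O(|\zeta|^2)>0,
\]
where $dr(\zeta)$ is the derivative of $r$ in the radial direction $\zeta$. Hence $\nabla r\neq0$.

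Now suppose that $\lambda|\zeta|^{13}\leq1/28$. Then $r_u\geq1/2$, so again $\nabla r\neq0$. Put
\[
Q=\dot a^2+\dot b^2+\dot v^2+(a^4+v^2)|\dot x_1|^2+(b^4+v^2)|\dot x_2|^2 .
\]
Expanding $P$ to second order gives
\begin{equation}\label{E:HessP}
\begin{split}
\tfrac12\cH_P(\dot\zeta,\dot\zeta)=Q&+v\,ab\,\re\bigl(\dot x_1\bar{\dot x}_2\bigr)\\
&+\dot v\,ab\,\re\bigl(\dot x_1\bar x_2+x_1\bar{\dot x}_2\bigr)+O(|\zeta|)\,Q .
\end{split}
\end{equation}
Indeed, each term not written out is bounded by a constant times $|\zeta|$ times a product of two of the quantities
\[
|\dot a|,\quad|\dot b|,\quad|\dot v|,\quad a^2|\dot x_1|,\quad b^2|\dot x_2|,\quad|v\dot x_1|,\quad|v\dot x_2|,
\]
and each of these is at most $Q^{1/2}$.

The second term on the right-hand side of \eqref{E:HessP} is at most $Q/2$ in modulus. For if $|b|\leq|a|$, it is bounded by $a^2|\dot x_1|\cdot|v\dot x_2|$, and the other case is symmetric.

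For the third term we use that $\dot\zeta$ is complex tangential. The derivatives of $P$ in the $z$ variables satisfy $\bigl|\sum_{k=1}^3P_{z_k}\dot z_k\bigr|\lesssim|\zeta|Q^{1/2}$. Since $|r_w|\geq1/4$, the equation $\partial r(\dot\zeta)=0$ yields
\[
|\dot v|\lesssim|\zeta|\,Q^{1/2}+\lambda|\zeta|^{13}|\dot\zeta| .
\]
Up to a constant factor, the third term is therefore bounded by
\[
|\zeta|^3\bigl(|a\dot x_1|+|b\dot x_2|\bigr)Q^{1/2}+\lambda|\zeta|^{16}|\dot\zeta|^2 .
\]
For any $\delta>0$ we have $|\zeta|^3|a|\leq\delta a^2+\delta^{-1}|\zeta|^6$, and likewise for $b$. Hence
\[
|\zeta|^3\bigl(|a\dot x_1|+|b\dot x_2|\bigr)\leq2\delta\,Q^{1/2}+2\delta^{-1}|\zeta|^6|\dot\zeta| .
\]
Fixing $\delta$ small, we conclude that the third term is at most $Q/4+C\bigl(|\zeta|^{12}+\lambda|\zeta|^{16}\bigr)|\dot\zeta|^2$ in modulus. Altogether,
\[
\tfrac12\cH_r(\dot\zeta,\dot\zeta)\geq\bigl(\tfrac14-C|\zeta|\bigr)Q+\bigl(7\lambda-C-C\lambda|\zeta|^4\bigr)|\zeta|^{12}|\dot\zeta|^2,
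\]
which is non-negative for large $\lambda$.
\end{proof}

Fix such a $\lambda$, and let $\Omega$ be the component of $\{r<0\}$ whose boundary contains $0$. By Lemma \ref{L:ExConvex} and the characterization recalled in Section \ref{S:Prelim}, $\Omega$ is a bounded $\C$-convex domain with smooth real-algebraic boundary. The next lemma completes the proof of Theorem \ref{T:Example}.

\begin{lemma}
There is no smooth local defining function $\rho$ for $\Omega$ near $0$ such that $\cL_\rho$ is non-negative on $\C^4$ at all boundary points near $0$.
\end{lemma}

\begin{proof}
Suppose $\rho=e^hr$ is such a function, with $h$ smooth and real. At a boundary point, a complex tangential vector $\xi$ satisfies
\[
\cL_\rho(\partial/\partial w,\xi)=e^h\bigl(\dbar_\xi r_w+r_w\,\dbar_\xi h\bigr),\qquad
\cL_\rho(\xi,\xi)=e^h\cL_r(\xi,\xi).
\]
The Cauchy--Schwarz inequality for $\cL_\rho$ therefore gives, near $0$,
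\begin{equation}\label{E:CS}
\bigl|\dbar_\xi h+r_w^{-1}\,\dbar_\xi r_w\bigr|^2\lesssim\cL_r(\xi,\xi).
\end{equation}

We use this at the boundary points with $v=0$. Near $0$ they form a graph $w=u(z)$, where $u$ is smooth and $u(z)=O(|z|^2)$. At these points,
\begin{align*}
r_{x_1}&=O(a^4+|z|^{12}), & r_{x_1\bar x_1}&=O(a^4+|z|^{12}),\\
r_w&=\tfrac12(1-i\theta)+O(|z|^{12}), & r_{w\bar x_1}&=-\tfrac i2\,\theta_{\bar x_1}+O(|z|^{12}).
\end{align*}
In particular, $r_{w\bar x_1}/r_w=-i\theta_{\bar x_1}+O(|z|^7)$ and $u_{\bar x_1}=O(a^4+|z|^{12})$.

Take $\xi=\partial/\partial x_1-(r_{x_1}/r_w)\,\partial/\partial w$. Then $\cL_r(\xi,\xi)=O(a^4+|z|^{12})$. Replacing $\dbar_\xi$ by $\partial/\partial\bar x_1$ inside the modulus in \eqref{E:CS} causes an error of the same order. Set
\[
h_0(z)=h(z,u(z)),\qquad f=h_0-i\theta .
\]
Then \eqref{E:CS} gives the first of the following inequalities, and the second follows by symmetry:
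\begin{equation}\label{E:f}
|f_{\bar x_1}|\lesssim a^2+|z|^6,\qquad|f_{\bar x_2}|\lesssim b^2+|z|^6 .
\end{equation}

Consider Taylor series at $0$ in the variables $a,b,x_1,\bar x_1,x_2,\bar x_2$. Give $a$ weight $3$ and all other variables weight $1$. The first inequality in \eqref{E:f} shows that the series of $f_{\bar x_1}$ contains no monomial of weight less than $6$. The monomial $ab\,x_2$ has weight $5$, so the coefficient of $ab\,\bar x_1x_2$ in $f$ is zero. In the same way, the second inequality shows that the coefficient of $ab\,x_1\bar x_2$ in $f$ is zero.

Both monomials have coefficient $1/2$ in $\theta$, hence coefficient $i/2$ in $h_0$. But $h_0$ is real-valued, so these two coefficients are complex conjugates of each other. This is a contradiction.
\end{proof}

\end{document}
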